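# Relativistic stars with a vacuum boundary: the unstable case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spherically symmetric solutions of the Einstein–Euler equations describing a gaseous star surrounded by vacuum. We prove that every static star with a growing radial mode is nonlinearly unstable. This includes all stars whose mass has negative derivative with respect to the central density and, when the sound speed has a positive limit, all stars of large central density. The proof is a bootstrap instability argument in which high-order time derivatives control the degenerate free boundary.

## 1. Introduction

### 1.1. Brief discussion of the model

A relativistic star is commonly modeled as a ball of perfect fluid governed by the Einstein–Euler equations. We set the gravitational constant and the speed of light equal to one. The baryon density $n$ determines the logarithmic enthalpy $h$, the energy density $\rho$, the pressure $p$ and the sound speed $c$. These satisfy
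$$\rho=\int_0^n e^h\,dn,\qquad \rho+p=ne^h,\qquad c^2=\frac{dp}{d\rho}=n\frac{dh}{dn}.$$
We assume throughout that, for some $\gamma>1$,
$$h=\mathsf h(n^{\gamma-1}),\qquad \mathsf h\in C^\infty([0,\infty)),\quad \mathsf h(0)=0,\quad \mathsf h'>0. \tag{1.1}$$
Examples are the Oppenheimer–Volkoff neutron gas, $e^h=\sqrt{1+n^{2/3}}$, and the polytropes $p=Kn^\gamma$.

Static stars solve the Tolman–Oppenheimer–Volkoff equations
$$m_0'=4\pi r^2\rho_0,\qquad \Gamma_0^2h_0'=-\frac{m_0}{r^2}-4\pi rp_0,\qquad \Gamma_0^2=1-\frac{2m_0}{r}. \tag{1.2}$$
They are parameterized by the central density $\rho_c$. The radius $r_*$ is the first zero of $h_0$, and the mass is $M(\rho_c)=m_0(r_*)$.

To describe motion, label each fluid shell by its equilibrium radius $r\in[0,r_*]$ and write the metric as
$$-e^{-2h}dt^2+(R'/\Gamma)^2dr^2+R^2d\Omega^2,\qquad \Gamma^2=1+U^2-\frac{2m}{R}.$$
Dots and primes denote $\partial_t$ and $\partial_r$. Put $\mathfrak n=r^2n_0/\Gamma_0$. For motions with the baryon number of the static star, the Einstein–Euler equations take the form found by Misner and Sharp [MS]:
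$$\dot R=e^{-h}U,\qquad \dot m=-4\pi R^2p\dot R, \tag{1.3a}$$
$$e^h\dot U=-\Gamma^2\frac{h'}{R'}-\frac{m+4\pi R^3p}{R^2}, \tag{1.3b}$$
$$nR^2R'=\Gamma\mathfrak n,\qquad m'=4\pi\rho R^2R'. \tag{1.3c}$$

At the surface $r=r_*$ the pressure vanishes and $t$ is proper time. Thus $m(t,r_*)$ is constant, and the star joins a Schwarzschild exterior of that mass [MS]. The sound speed vanishes like $\sqrt{r_*-r}$, so the system degenerates at the surface. This is called a *physical vacuum* boundary.

### 1.2. Statement of the main result

The following is an informal version of Theorem 5.1 and Proposition 3.3.

**Theorem 1.1 (Nonlinear instability of relativistic stars).** *Assume (1.1). Every static star of finite radius with a growing radial mode is nonlinearly unstable. In particular, a star of finite radius is nonlinearly unstable in each of the following cases:*

1. *$M'(\rho_c)<0$;*
2. *$c^2\to\lambda\in(0,1]$ as $n\to\infty$, and $\rho_c$ exceeds a threshold depending only on the equation of state.*

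Instability means the following. There are perturbations of arbitrarily small size $\iota$, measured with any prescribed number of derivatives, that preserve the mass and the baryon number. After a time of order $\log(1/\iota)$, the radius, the surface velocity and the central pressure have changed by amounts independent of $\iota$. These quantities are geometric. Since the surface velocity vanishes for every static star, the solution moves away from the whole static family.

The radius is always finite when $\gamma\ge4/3$. Both cases therefore apply to the neutron gas and to the polytropes with $4/3\le\gamma\le2$. We make no claim about the final fate of the perturbed star, or about stars without a growing mode.

## 2. Background, preliminaries, and discussion

### 2.1. Previous work

Oppenheimer and Volkoff [OV] found that neutron stars have a maximum mass. Chandrasekhar [C] derived the equation for radial pulsations, and the relation between its growing modes and the turning points of $M(\rho_c)$ was developed in [HTWW]. This linear theory is now rigorous. Hadžić, Lin and Rein [HLR] proved linear instability at large central redshift, and Hadžić and Lin [HL] proved the turning point principle. The large-density limit of (1.2) is analyzed in [HRU].

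Nonlinear results mostly concern Newtonian gravity. Jang [J] proved instability of Lane–Emden stars with $6/5<\gamma<4/3$; see also the recent preprint of Lin and Wu [LW]. In general relativity, the closest result is that of Hao and Miao [HM] on the hard phase model. There the density is positive at the surface and the sound speed is one, so the equations do not degenerate.

For gaseous relativistic stars, Makino [M] constructed solutions near equilibrium on fixed time intervals, for special exponents $\gamma$. Local well-posedness with a physical vacuum on Minkowski space is proved in [DIT]. To the best of our knowledge, nonlinear instability has not previously been proved for any gaseous star in general relativity.

### 2.2. Equilibria

For each $\rho_c>0$, the system (1.2) has a unique regular solution [RS]. The functions $h_0$ and $m_0/r^3$ are smooth functions of $r^2$ near the center. The solution continues as long as $p_0>0$, and $2m_0<r$ holds up to and including the surface.

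Set $\alpha=1/(\gamma-1)$. If $\alpha\le3$, then $r_*<\infty$. Otherwise (1.2) would give $h_0\ge m_0/r$. Since $\rho_0\gtrsim h_0^3$, we would have $m_0'\gtrsim m_0^3/r$, which forces blow-up at a finite radius.

From now on we fix a star of finite radius and put $z=n_0^{\gamma-1}$. Since $h_0'(r_*)<0$,
$$z\asymp r_*-r,\qquad n_0=z^\alpha,\qquad p_0\asymp z^{\alpha+1},\qquad c_0^2\asymp z.$$

We measure spatial regularity with the vector field $X=zr^{-1}\partial_r$. Near the center it is a positive multiple of $\partial/\partial(r^2)$. Near the surface, all equilibrium coefficients below are smooth functions of $(r,m_0,z,z^\alpha)$. By (1.2), $X$ preserves this class.

### 2.3. Heuristics for the origin of the instability

Passing from one static star to a neighboring one produces a zero-frequency solution of the pulsation equation. It is proportional to $\partial m_0/\partial\rho_c$, which is positive near the center. If $M'(\rho_c)<0$, it must cross zero inside the star. Sturm theory then predicts a mode with negative squared frequency, in which all shells move in the same direction. Section 3 makes this precise.

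### 2.4. Summary of techniques and plan of paper

Our plan comes from Remond-Tiedrez and Tice [RT], who apply the bootstrap method of Guo and Strauss [GS] to an anisotropic micropolar fluid. They isolate the unstable block of the linearization and select its fastest growing mode. A chain of energy inequalities then keeps high-order norms from outgrowing that mode. The quadratic nonlinearity consequently remains negligible until the perturbation reaches a fixed size.

Three changes are needed for a star.

First, there is no viscosity to absorb a loss of derivatives. We find variables in which the system reads $A(u)\dot u=Ju+Bu+N(u)$, with $J$ skew-adjoint and independent of $u$. We prove the growth bound with the variable coefficient $A$ retained. The use of a variational characterization to bound the growth rate is in the spirit of [GT].

Second, the energy has weights that vanish at the center and at the surface. We commute only with $\partial_t$, and use a second chain of inequalities to exchange time derivatives for weights. Time derivatives and Hardy inequalities are standard tools at a physical vacuum [CS, JM].

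Third, we need solutions for every $\gamma>1$. We construct them from $t=-\infty$, as in the Lyapunov–Perron method and in [DM]. This avoids compatibility conditions at the surface, and the bootstrap estimate then also yields existence.

Section 3 treats the linearization, Section 4 the nonlinear estimates, and Section 5 the instability. The appendices contain the supporting existence, regularity and uniqueness results, and some elementary inequalities.

### 2.5. Notation

Implicit constants may depend on the star, the equation of state and the number of derivatives considered. A function $F(r,u)$, defined for $|u|\le\delta_0$, is *regular* if all derivatives $X^i\partial_u^jF$ are bounded. For a function $g$ on $(-\infty,0]\times(0,r_*)$, we define a function of $r$ by
$$|g|_{j,b}^2=\sum_{i\le j}\int_{-\infty}^0e^{-2bt}|\partial_t^ig|^2\,dt .$$

## 3. Analysis of the linearization

### 3.1. The block structure

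Supplement (1.3a) with
$$\frac{\mathfrak ne^{2h}}{\Gamma R^4}\big(\partial_t(R^2U)-S\big)=-p',\qquad \frac{\Gamma\mathfrak n}{n^2c^2}\dot p=-(R^2U)', \tag{3.1}$$
where $S=e^{-h}(2RU^2-m-4\pi R^3p)$.

**Lemma 3.1 (Propagation of the constraints).** *For solutions of (1.3a) and (3.1), the distributions*
$$(R^3/3)'-\Gamma\mathfrak n/n\qquad\text{and}\qquad m'-4\pi\rho\Gamma\mathfrak n/n$$
*are independent of time. The system (1.3) is equivalent to (1.3a), (3.1) and the vanishing of these two quantities.*

*Proof.* The first equation in (3.1) is (1.3b) with $1/R'$ replaced by $nR^2/(\Gamma\mathfrak n)$. Together with (1.3a), it gives $\dot\Gamma=-nh'e^{-h}R^2U/\mathfrak n$. The second equation in (3.1) is then equivalent to
$$\partial_t(\Gamma\mathfrak n/n)=(e^{-h}R^2U)'=\partial_t(R^3/3)'.$$
Using $\dot\rho=e^h\dot n$ and $p'=(\rho+p)h'$, we also obtain $\partial_t(\rho\Gamma\mathfrak n/n)=-(pe^{-h}R^2U)'=\dot m'/(4\pi)$. Both assertions follow. ∎

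Introduce the perturbation $u=(v,q,Y,\nu)$ by
$$R=r(1+y),\qquad m=m_0+r^3\mu,\qquad R^2U=r^3v,\qquad p=p_0(1+q),$$
$$Y=e^{h_0}y,\qquad \nu=\mu+4\pi p_0y.$$
Let $\Theta=e^{-2h_0}/\Gamma_0$, and define
$$Tv=-\frac{n_0c_0^2}{r^2p_0}(r^3v)',\qquad T^*q=\frac{\Gamma_0^3}{rn_0}(\Theta p_0q)'.$$
Equations (1.3a) and (3.1) become
$$\begin{aligned}
a_1\dot v&=-T^*q+g,& \dot Y&=e^{h_0-h}(1+y)^{-2}v,\\
a_2\dot q&=Tv,& \dot\nu&=-4\pi e^{-h}\big(p-p_0(1+y)^{-2}\big)v,
\end{aligned} \tag{3.2}$$
where
$$a_1=\frac{\Gamma_0e^{2(h-h_0)}}{\Gamma(1+y)^4},\qquad a_2=\frac{\Gamma n_0^2c_0^2}{\Gamma_0n^2c^2},\qquad g=\frac{a_1S-S_0}{r^3}+\Gamma_0^2e^{-2h_0}\frac{\Theta'p_0}{r\Theta n_0}\,q.$$

We linearize $g$ at $u=0$. By (1.2),
$$S_0=r^2\Gamma_0^2e^{-h_0}h_0',\qquad \frac{\Theta'}{\Theta}=-h_0'+\frac{4\pi rn_0e^{h_0}}{\Gamma_0^2}.$$
Since $\partial_qh=p_0e^{-h_0}/n_0$, we have $\partial_q(a_1S)=(S_0-4\pi r^3n_0)\partial_qh$. This cancels the derivative of the last term of $g$. The variable $v$ enters $g$ quadratically.

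When $q=\nu=0$, the first variations are
$$\delta\Gamma/\Gamma_0=-rh_0'y,\qquad \delta a_1=(rh_0'-4)y,\qquad \delta S=-8\pi r^3p_0e^{-h_0}y.$$
Hence the linear part of $g$ is $VY+V_1\nu$, where $V_1$ is bounded and
$$V=e^{-2h_0}\Big(\Gamma_0^2\big(h_0'^2-4h_0'/r\big)-8\pi p_0\Big).$$

We can therefore write (3.2) as
$$A(u)\dot u=Ju+Bu+N(u), \tag{3.3}$$
with
$$A=\operatorname{diag}(a_1,a_2,1,1),\qquad Ju=(-T^*q,Tv,0,0),\qquad Bu=(VY+V_1\nu,0,v,0).$$
Here $A(0)=I$, the function $N$ vanishes to second order at $u=0$, and its second component is zero.

The natural weights are
$$\sigma_1=\frac{r^4n_0}{\Gamma_0^3}\asymp r^4z^\alpha,\qquad \sigma_2=\frac{\Theta r^2p_0^2}{n_0c_0^2}\asymp r^2z^{\alpha+1}.$$
Let $H$ be the space in which $v,Y,\nu\in L^2(\sigma_1dr)$ and $q\in L^2(\sigma_2dr)$. We write $\|\cdot\|$ for the norm of $H$ and of its factors. Give $T:L^2(\sigma_1)\to L^2(\sigma_2)$ and $T^*:L^2(\sigma_2)\to L^2(\sigma_1)$ their maximal domains.

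Define the positive operators
$$I_1f=r^{-3}\int_0^rs^2f\,ds,\qquad I_2f=z^{-\alpha-1}\int_r^{r_*}sz^\alpha f\,ds,$$
and the weights
$$\omega_0=r^{3/2}z^{(\alpha+1)/2},\qquad \omega_i=z^{(\alpha+1-i)_+/2}\quad(i\ge1).$$
Put $\ell=\lceil\alpha\rceil+1$, so that $\omega_\ell=1$.

**Lemma 3.2 (Pointwise bounds).** *The operators $T$ and $T^*$ are mutually adjoint, so $J$ is skew-adjoint on $H$. On their domains,*
$$|v|\lesssim I_1|Tv|\lesssim r^{-3/2}z^{-\alpha/2}\|Tv\|,\qquad |q|\lesssim I_2|T^*q|\lesssim r^{-1/2}z^{-(\alpha+1)/2}\|T^*q\|. \tag{3.4}$$
*Moreover, for $i\ge0$,*
$$(I_1+I_2)\omega_i^{-1}\lesssim\omega_i^{-1},\qquad (I_1I_2+I_2I_1)\omega_i^{-1}\lesssim\omega_{i+1}^{-1}. \tag{3.5}$$

*Proof.* The derivative $(r^3v)'$ is integrable near $0$, so $r^3v$ has a limit there. The limit is zero because $r^{-3}\notin L^2(\sigma_1)$. Similarly, $\Theta p_0q\to0$ at $r_*$ because $1/p_0\notin L^2(\sigma_2)$. Integration and the Cauchy–Schwarz inequality give (3.4).

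The boundary term in $\langle Tv,q\rangle-\langle v,T^*q\rangle$ is $-r^3v\,\Theta p_0q=O(rz^{1/2})$, which vanishes at both ends. Both operators are closed and maximal, so they are mutually adjoint.

For $0\le a\le3/2$ and $0\le b<\alpha+1$, direct integration gives
$$I_1(r^{-a}z^{-b})\lesssim r^{-a}z^{-(b-1/2)_+},\qquad I_2(r^{-a}z^{-b})\lesssim z^{-b}.$$
These bounds imply (3.5). ∎

### 3.2. Spectral analysis

In the linearized system, $\nu$ is constant in time. When $\nu=0$ and $q=TY$, the remaining block is Chandrasekhar's equation
$$\ddot Y+(T^*T-V)Y=0.$$
With $\zeta=r^3Y$, $P=\Theta n_0c_0^2/r^2$ and $W=n_0/(r^2\Gamma_0^3)$, its quadratic form is
$$\mathcal Q(Y)=\|TY\|^2-\langle VY,Y\rangle=\int_0^{r_*}\big(P\zeta'^2-WV\zeta^2\big)\,dr.$$
We say that the star *has a growing mode* if $\mathcal Q$ takes a negative value.

The next proposition is known in substance [HL, HLR]. We include a proof under our hypotheses.

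**Proposition 3.3 (Criteria for a growing mode).** *The star has a growing mode in both cases of Theorem 1.1.*

*Proof.* Let $D=\partial m_0/\partial\rho_c$ and $E=\partial h_0/\partial\rho_c$, taken at fixed $r$. Near the center, $D\sim4\pi r^3/3$.

**Step 1: it suffices that $D$ be negative somewhere in $(0,r_*)$.** Put
$$\zeta=\frac{D}{4\pi n_0},\qquad \xi=\frac{e^{-h_0}\zeta}{r^2},\qquad \varrho=4\pi(\rho_0+p_0),\qquad \Psi=\frac{n_0e^{-h_0}}{\Gamma_0}.$$
Differentiating the first equation of (1.2) in $\rho_c$ gives
$$P\zeta'=\Psi(E-h_0'\xi),\qquad \xi'=\frac{E-h_0'\xi}{c_0^2}-\Big(h_0'+\frac2r\Big)\xi.$$
We also have $\Psi'/\Psi=h_0'/c_0^2+r\varrho/\Gamma_0^2$. Differentiating the second equation of (1.2) in $\rho_c$ and in $r$ gives
$$\Gamma_0^2E'+r\varrho E=\varrho(2rh_0'-1)\xi,$$
$$\Gamma_0^2h_0''+r\varrho h_0'=\varrho(2rh_0'-1)+2\Gamma_0^2h_0'^2+2m_0/r^3.$$
Consequently,
$$\frac{\Gamma_0^2}{\Psi}(P\zeta')'=\Gamma_0^2\Big(E'-h_0''\xi+h_0'^2\xi+\frac{2h_0'\xi}{r}\Big)+r\varrho(E-h_0'\xi)=-e^{2h_0}V\xi.$$
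This says that $(P\zeta')'+WV\zeta=0$.

Let $Y$ equal $\zeta/r^3$ up to the first positive zero of $D$, and zero afterwards. Integration by parts gives $\mathcal Q(Y)=0$. If $\mathcal Q$ were nonnegative, $Y$ would be a minimizer and would solve the differential equation on all of $(0,r_*)$. This is impossible, since $Y$ is nonzero and vanishes on an interval.

**Step 2: the case $M'(\rho_c)<0$.** Near the surface, use $h$ as the independent variable in (1.2). The resulting system for $(r,m)$ is continuous in $h$ and smooth in $(r,m)$, up to $h=0$. Its solution is therefore $C^1$ in $\rho_c$, and
$$D=\partial_{\rho_c}m|_h-4\pi r^2\rho_0\,\partial_{\rho_c}r|_h\longrightarrow M'(\rho_c)\qquad\text{as }r\to r_*.$$
Step 1 applies.

**Step 3: large central density.** Multiply $r$ and $m_0$ by $\sqrt{\rho_c}$, and divide $\rho_0$ and $p_0$ by $\rho_c$. As $\rho_c\to\infty$, the rescaled equations of state converge in $C^1_{\rm loc}(0,\infty)$ to $p=\lambda\rho$. The static equations have the Volterra form
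$$p(r)=p(0)-\int_0^rs(\rho+p)\frac{\bar m+4\pi p}{1-2s^2\bar m}\,ds,\qquad \bar m(s)=4\pi\int_0^1\tau^2\rho(\tau s)\,d\tau.$$
Thus the rescaled solutions, and their derivatives with respect to the central density, converge on bounded intervals. The limit exists and has positive pressure for all $r$. It remains to show that $D$ is negative somewhere for this limit.

For $p=\lambda\rho$, the solutions are the rescalings $\kappa^{-1}m(\kappa r)$. Hence $D$ has the sign of $x_1'$, where $x_1=m/r$. With $x_2=4\pi r^2\rho$,
$$rx_1'=x_2-x_1,\qquad rx_2'=x_2\Big(2-\frac{1+\lambda}{\lambda}\,\frac{x_1+\lambda x_2}{1-2x_1}\Big).$$
The only positive rest point is $x_1=x_2=x_*:=2\lambda/(1+6\lambda+\lambda^2)$.

Suppose that $x_1'\ge0$ everywhere, so that $x_2\ge x_1$. If $x_1$ ever exceeded $x_*$, then $rx_2'/x_2$ would thereafter be bounded above by a negative constant. This would force $x_2\to0$, contradicting $x_2\ge x_1$. Hence $x_1\le x_*$. The second equation also shows that $x_2$ is bounded.

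Since $x_1$ is monotone, the orbit converges to the positive rest point. The Jacobian there has trace $-(1+3\lambda)/(1+\lambda)$ and discriminant $(\lambda^2-42\lambda-7)/(1+\lambda)^2<0$. The rest point is a stable focus, which contradicts the monotonicity of $x_1$. ∎

### 3.3. A maximally unstable solution

For the rest of the paper the star is assumed to have a growing mode. Define $\eta>0$ by
$$-\eta^2=\inf_{\|Y\|=1}\mathcal Q(Y). \tag{3.6}$$

**Proposition 3.4 (Maximal growing mode).** *The infimum is attained at a function $Y_1$ that is continuous and strictly positive on $[0,r_*]$. The function $q_1=TY_1$ is bounded, and $q_1(0)<0$. Moreover,*
$$u_*=e^{\eta t}(\eta Y_1,\,q_1,\,Y_1,\,0)$$
*solves $\dot u=Ju+Bu$.*

*Proof.* A minimizing sequence is locally bounded in $H^1$. By (3.4), it is dominated by a multiple of $r^{-3/2}z^{-\alpha/2}$, which belongs to $L^2(\sigma_1)$. A subsequence therefore converges strongly to a minimizer $Y_1$. We may replace $Y_1$ by $|Y_1|$. The Euler–Lagrange equation is
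$$T^*q_1=(V-\eta^2)Y_1.$$
It shows that $u_*$ is a solution and, by uniqueness for ordinary differential equations, that $Y_1>0$ in $(0,r_*)$.

By (3.4), both $|Y_1|$ and $|q_1|$ are $O(\omega_0^{-1})$. They also satisfy $|Y_1|\lesssim I_1|q_1|$ and $|q_1|\lesssim I_2|Y_1|$. Applying (3.5) $\ell$ times shows that both are bounded. The equations then show that $Y_1$ extends continuously to both ends and that $q_1$ extends continuously to $0$. Furthermore, $q_1(0)$ is a negative multiple of $Y_1(0)$.

If $q_1(0)=0$, then
$$\sup_{(0,r)}|q_1|\lesssim r^2\sup_{(0,r)}|Y_1|\lesssim r^2\sup_{(0,r)}|q_1|$$
for small $r$. If $Y_1(r_*)=0$, then
$$\sup_{(r,r_*)}|Y_1|\lesssim(r_*-r)\sup_{(r,r_*)}|q_1|\lesssim(r_*-r)\sup_{(r,r_*)}|Y_1|$$
for $r$ near $r_*$. Either possibility would make $Y_1$ vanish on an interval. ∎

### 3.4. The growth bound

Fix $\beta=3\eta/2$. What matters is that $\eta<\beta<2\eta$. Write
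$$\|f\|_*^2=\int_{-\infty}^0e^{-2\beta t}\|f(t)\|^2\,dt.$$
We consider the linear problem
$$A\dot w-Jw-Bw=f,\qquad t\le0, \tag{3.7}$$
where $A=\operatorname{diag}(a_1,a_2,1,1)$ has given coefficients depending on $(t,r)$.

**Proposition 3.5 (Low-order estimate).** *There is $\delta>0$ with the following property. If $|a_i-1|+|\dot a_i|\le\delta$, and $w$ solves (3.7) with $\|w\|_*$, $\|\dot w\|_*$ and $\|Jw\|_*$ finite, then $\|w\|_*\lesssim\|f\|_*$.*

*Proof.* Write $w=(v,q,Y,\nu)$ and $Z=\int_{-\infty}^tv$. Introduce the Hilbert norm
$$\|g\|_\sharp^2=\|g(0)\|^2+2\beta\|g\|_*^2.$$
By Lemma B.1, $\beta\|Z\|_\sharp\le\|v\|_\sharp$ and $\|\nu\|_*+\|Y-Z\|_*\lesssim\|f\|_*$. Hence
$$a_1\dot v+T^*q-VZ=\tilde f,\qquad \|\tilde f\|_*\lesssim\|f\|_*.$$

Let $\mathcal E=\langle a_1v,v\rangle+\langle a_2q,q\rangle-\langle VZ,Z\rangle$. Then
$$\dot{\mathcal E}=2\langle\tilde f,v\rangle+2\langle f_2,q\rangle+\langle\dot a_1v,v\rangle+\langle\dot a_2q,q\rangle.$$
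Put
$$\mathsf E=\|v\|_\sharp^2+\|q\|_\sharp^2,\qquad \mathsf e=\delta\mathsf E+\|f\|_*\mathsf E^{1/2}+\|f\|_*^2.$$
Integrating the energy identity against $e^{-2\beta t}$ gives
$$\mathsf E\le\langle VZ,Z\rangle_\sharp+C\mathsf e. \tag{3.8}$$

The second equation of (3.7) gives $TZ=a_2q-\int_{-\infty}^t(f_2+\dot a_2q)$. Thus $\|TZ\|_\sharp^2\le\|q\|_\sharp^2+C\mathsf e$. The maximality (3.6) now yields
$$\langle VZ,Z\rangle_\sharp\le\|TZ\|_\sharp^2+\eta^2\|Z\|_\sharp^2\le\|q\|_\sharp^2+\tfrac49\|v\|_\sharp^2+C\mathsf e.$$
Inserting this into (3.8) shows that $\|v\|_\sharp^2\lesssim\mathsf e$.

Since $V$ is bounded, we also have $\langle VZ,Z\rangle_\sharp\lesssim\|v\|_\sharp^2$. A second use of (3.8) gives $\mathsf E\lesssim\mathsf e$. For small $\delta$, this implies $\mathsf E\lesssim\|f\|_*^2$. The bounds for $Y$ and $\nu$ follow. ∎

## 4. Nonlinear energy estimates

Fix an integer $k\ge2\ell+3$, and define
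$$\mathcal N_b(u)=\Big(\sum_{j\le k}\int_{-\infty}^0e^{-2bt}\|\partial_t^ju\|^2\,dt\Big)^{1/2}+\sum_{i=0}^{\ell}\operatorname*{ess\,sup}_r\,\omega_i\,|u|_{k-1-2i,b}.$$
Since $\omega_\ell=1$, this norm controls $\sup_r|u|_{2,b}$. It also gives
$$|\partial_t^ju|\lesssim e^{bt}\mathcal N_b(u)\qquad\text{for }j\le k-2\ell-2. \tag{4.1}$$
By weak lower semicontinuity in $t$ and Fatou's lemma, the balls of $\mathcal N_\beta$ are closed for the norm $\|\cdot\|_*$. Being convex, they are also weakly closed.

### 4.1. Estimating the nonlinearity

Write $\mathbf a(u)=(a_1-1,a_2-1,0,0)$, regarded as an $H$-valued function.

**Proposition 4.1 (Estimate of the nonlinearity).** *If $\mathcal N_{\beta/2}(u)$ is sufficiently small, then*
$$\mathcal N_{\beta/2}(\mathbf a(u))\lesssim\mathcal N_{\beta/2}(u),\qquad \mathcal N_\beta(N(u))\lesssim\mathcal N_{\beta/2}(u)^2. \tag{4.2}$$
*If $u$ and $\tilde u$ are functions of $r$ bounded by $\delta\le\delta_0$, then*
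$$\|\mathbf a(u)-\mathbf a(\tilde u)\|\lesssim\|u-\tilde u\|,\qquad \|N(u)-N(\tilde u)\|\lesssim\delta\|u-\tilde u\|. \tag{4.3}$$

*Proof.* In terms of $x=n^{\gamma-1}$, assumption (1.1) gives $p=x^{\alpha+1}\mathsf p(x)$ with $\mathsf p$ smooth and positive. Thus $x\mapsto p^{1/(\alpha+1)}$ is smooth with positive derivative, including at $x=0$. The relation $p=p_0(1+q)$ therefore gives $x=z\,\mathsf x(z,q)$ with $\mathsf x$ smooth and positive.

It follows that $n/n_0$ and $c^2/c_0^2$ are regular, and that $\partial_qh$ and $\partial_qp$ are $z$ times regular functions. Also,
$$\Gamma^2=1+r^2\Big(\frac{v^2}{(1+y)^4}-\frac{2(m_0/r^3+\mu)}{1+y}\Big).$$
The explicit formulas in (3.2) now show that, with regular functions $F$ and $G$:

- $a_1-1$ and the components of $N$ have the form $F(r,v,Y,\nu)+zq\,G(r,u)$;
- $a_2-1$ has the form $F(r,q)+r^2(v,Y,\nu)\cdot G(r,u)$.

In each case $F$ vanishes at $u=0$. For $N$, the function $F$ vanishes to second order and $G$ vanishes to first order.

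At each fixed $r$, Lemma B.2 gives
$$|\mathbf a(u)|_{j,\beta/2}\lesssim|u|_{j,\beta/2},\qquad |N(u)|_{j,\beta}\lesssim|u|_{1,\beta/2}|u|_{j,\beta/2}.$$
These bound the supremum terms in (4.2).

For the integral terms, apply Lemma B.2 separately to the two summands above. Each $F$ depends only on components carrying the weight in which $F$ is measured. The other summands are controlled because
$$z^2\sigma_1+r^4\sigma_2\lesssim\min(\sigma_1,\sigma_2).$$
The same decomposition and the mean value theorem prove (4.3). ∎

### 4.2. The chain of energy inequalities

**Proposition 4.2 (Bootstrap energy inequality).** *There is $\delta>0$, depending on $k$, with the following property. Suppose that $\mathbf a=(a_1-1,a_2-1,0,0)$ satisfies $\mathcal N_{\beta/2}(\mathbf a)\le\delta$ and that $\mathcal N_\beta(f)<\infty$. Then (3.7) has a unique solution with $\mathcal N_\beta(w)<\infty$, and*
$$\mathcal N_\beta(w)\lesssim\mathcal N_\beta(f).$$

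*Proof.* Uniqueness follows from Proposition 3.5. In Steps 1–3, assume in addition that all time derivatives of $\mathbf a$ and $f$ are bounded, and that $f$ vanishes for sufficiently negative $t$. Let $w=(v,q,Y,\nu)$ be the solution given by Lemma A.1. We abbreviate $|\cdot|_{j,\beta}$ to $|\cdot|_j$.

**Step 1: pointwise inequalities.** Suppose for now that $\mathcal N_\beta(w)<\infty$, and put
$$\Lambda=\mathcal N_\beta(f)+\delta\mathcal N_\beta(w),\qquad F_j=|f|_j+|\mathbf a|_{j,\beta/2}\,\mathcal N_\beta(w).$$
By definition, $F_{k-1-2i}\le\Lambda/\omega_i$ for $0\le i\le\ell$.

Lemma B.2 gives
$$|a_1\dot v|_j\lesssim|v|_{j+1}+F_j,\qquad |a_2\dot q|_j\lesssim|q|_{j+1}+F_j.$$
Use the last two equations of (3.7) with Lemma B.1. Then use the first two with (3.4) and Minkowski's inequality. For $1\le j<k$, we obtain
$$\begin{gathered}
|(Y,\nu)|_j\lesssim|v|_j+F_j,\\
|v|_j\lesssim I_1\big(|q|_{j+1}+F_j\big),\qquad |q|_j\lesssim I_2\big(|v|_{j+1}+F_j\big).
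\end{gathered} \tag{4.4}$$

**Step 2: time derivatives.** For $j\le k$, the function $\partial_t^jw$ solves (3.7) with right-hand side $\partial_t^jf-[\partial_t^j,A]\dot w$. Apply the commutator inequality of Lemma B.2 at each $r$, and put the factor with two derivatives in $L^\infty_r$. Since $A$ is diagonal, the other factor carries the correct weight. Thus
$$\|[\partial_t^j,A]\dot w\|_*\lesssim\delta\mathcal N_\beta(w).$$
Proposition 3.5 gives $\|\partial_t^jw\|_*\lesssim\Lambda$ for $j\le k$. Equation (3.7) and the product inequality then give $\|J\partial_t^jw\|_*\lesssim\Lambda$ for $j\le k-1$.

**Step 3: removal of the weights.** Step 2, (3.4) and the first inequality in (4.4) show that $|w|_{k-1}\lesssim\Lambda/\omega_0$.

Let $j=k-1-2i$ with $1\le i\le\ell$, and suppose that $|w|_{j+2}\lesssim\Lambda/\omega_{i-1}$. Applying (4.4) twice gives
$$|v|_j+|q|_j\lesssim(I_1I_2+I_2I_1)\big(|w|_{j+2}+F_{j+2}\big)+(I_1+I_2)F_j.$$
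By (3.5), the right-hand side is $O(\Lambda/\omega_i)$. The components $Y$ and $\nu$ obey the same bound by (4.4). Induction proves
$$\mathcal N_\beta(w)\lesssim\mathcal N_\beta(f)+\delta\mathcal N_\beta(w),$$
and the last term can be absorbed.

We still have to justify $\mathcal N_\beta(w)<\infty$. Lemma A.1 bounds all time derivatives of $w$ and $Jw$ in $H$. Since all time derivatives of the coefficients are bounded, (4.4) also holds with $F_j=|f|_j$ and with larger constants. The same induction then proves finiteness.

**Step 4: approximation.** For general data, mollify $\mathbf a$ and $f$ in time with a kernel that uses only past values. This does not increase their norms, and it makes all their time derivatives bounded. Next, multiply $f$ by translates of a fixed cutoff, vanishing for $t\le-n$. Steps 1–3 give solutions with uniformly bounded $\mathcal N_\beta$ norms.

The coefficients converge uniformly, and the right-hand sides converge in $\|\cdot\|_*$. Since $J$ is closed, a weak limit solves (3.7). It satisfies the same estimate. ∎

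## 5. The bootstrap instability argument

**Theorem 5.1 (Bootstrap instability).** *Assume (1.1), and fix a static star of finite radius with a growing mode. Let $\eta$ be given by (3.6), and let $s\ge4$ be an integer. There are $\theta,C>0$ such that, for every $0<\iota<\theta$ and either choice of sign, (1.3) has a solution on*
$$0\le t\le T_\iota:=\eta^{-1}\log(\theta/\iota)$$
*with the following properties.*

1. *It has the mass and baryon number of the static star, and*
$$\sum_{i,j\le s}\sup_r\big|X^i\partial_t^j(u,R'-1)\big|\le C\iota e^{\eta t}.$$
2. *Every shell moves in the chosen direction: $\pm\dot R>0$ for $0<r\le r_*$.*
3. *At time $T_\iota$,*
$$\pm\big(R(T_\iota,r_*)-r_*\big)\ge\frac{\theta}{C},\qquad \pm\dot R(T_\iota,r_*)\ge\frac{\theta}{C},\qquad \mp\big(p(T_\iota,0)-p_0(0)\big)\ge\frac{\theta}{C}.$$
4. *It is the only solution with its initial data for which $u$ and $\dot u$ are bounded.*

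*Proof.* Take $k=2\ell+2+3s$.

**Step 1: a solution on $(-\infty,0]$.** We seek $u=\varepsilon u_*+w$, with $\varepsilon$ small. Equation (3.3) becomes
$$A(u)\dot w-Jw-Bw=N(u)-\varepsilon(A(u)-I)\dot u_*. \tag{5.1}$$
Given $\bar w$ with $\mathcal N_\beta(\bar w)\le|\varepsilon|$, put $\bar u=\varepsilon u_*+\bar w$. Since $\beta/2<\eta$, Proposition 3.4 gives $\mathcal N_{\beta/2}(\bar u)\lesssim|\varepsilon|$.

Replace $u$ by $\bar u$ in (5.1). By Proposition 4.1, the coefficient satisfies the hypothesis of Proposition 4.2, and the right-hand side has $\mathcal N_\beta$ norm $O(\varepsilon^2)$. We obtain a solution $w$ with
$$\mathcal N_\beta(w)\le C\varepsilon^2\le|\varepsilon|. \tag{5.2}$$

Let $w_1,w_2$ correspond to $\bar w_1,\bar w_2$. Their difference solves (3.7) with coefficient $A(\bar u_1)$ and right-hand side
$$N(\bar u_1)-N(\bar u_2)-\big(A(\bar u_1)-A(\bar u_2)\big)(\varepsilon\dot u_*+\dot w_2).$$
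By (4.1), (4.3) and Proposition 3.5,
$$\|w_1-w_2\|_*\lesssim|\varepsilon|\,\|\bar w_1-\bar w_2\|_*.$$
The ball $\mathcal N_\beta\le|\varepsilon|$ is complete for $\|\cdot\|_*$, so the map $\bar w\mapsto w$ has a fixed point. By (4.1) and (5.2), the resulting solution of (3.3) satisfies
$$|\partial_t^j(u-\varepsilon u_*)|\lesssim\varepsilon^2e^{\beta t},\qquad t\le0,\quad j\le3s. \tag{5.3}$$

**Step 2: the Einstein–Euler equations.** As $t\to-\infty$, the solution converges uniformly to the equilibrium. The two time-independent distributions in Lemma 3.1 therefore vanish, and (1.3) holds. Lemma A.2 supplies the spatial derivative bounds.

The pressure $p=p_0(1+q)$ is positive inside the star and vanishes at the surface. Hence $m(t,r_*)=M$. The baryon number is $4\pi\int_0^{r_*}\mathfrak n\,dr$, by (1.3c).

At the center, $R'-R/r=2r^2\partial_{r^2}y$, and $\Gamma-1$ is $r^2$ times a regular function of $u$. The metric is therefore $C^2$ in Cartesian coordinates there.

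**Step 3: departure from equilibrium.** We have $R=r(1+e^{-h_0}Y)$ and $p=p_0(1+q)$. By Proposition 3.4, $\min Y_1>0$ and $q_1(0)<0$. Choose $\theta$ small and set $\varepsilon=\pm\theta$. Since $\beta>\eta$, (5.3) gives $\pm\dot R>0$ for all $t\le0$ and $r>0$. It also gives the three inequalities in part 3 at $t=0$.

Finally, translate time by $T_\iota$. The identity $\theta e^{\eta(t-T_\iota)}=\iota e^{\eta t}$ gives parts 1–3. Part 4 is Lemma A.3. ∎

Theorem 1.1 follows from Theorem 5.1 and Proposition 3.3.

## Appendix A. Existence, regularity, and uniqueness

**Lemma A.1 (Linear existence).** *Suppose that $a_1,a_2\ge1/2$, that all time derivatives of $A$ and $f$ are bounded, and that $f=0$ for $t\le-n$. Then (3.7) has a solution which vanishes for $t\le-n$ and is smooth in time with values in the domain of $J$.*

*Proof.* Replace $J$ by the bounded skew-adjoint operator $J_\kappa=J(I-\kappa J^2)^{-1}$, where $\kappa>0$. Solve the resulting ordinary differential equation in $H$ with zero data at $t=-n$. Differentiate it $j$ times and pair with $\partial_t^jw$. The term containing $J_\kappa$ vanishes. Gronwall's inequality and induction on $j$ give bounds on $[-n,0]$ that are independent of $\kappa$.

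Since $J_\kappa\psi\to J\psi$ on the domain of $J$, a weak limit solves (3.7) when tested against that domain. Skew-adjointness then places the limit, and all its time derivatives, in the domain of $J$. ∎

**Lemma A.2 (Spatial regularity).** *The solution constructed in Step 1 of Theorem 5.1 satisfies*
$$|X^i\partial_t^j(u,R'-1)|\lesssim|\varepsilon|e^{\eta t}\qquad\text{for }i,j\le s.$$

*Proof.* Say that a function has order $(i,j)$ if this bound holds with up to $i$ factors of $X$ and $j$ time derivatives. Regular functions vanishing at zero preserve this property. By (5.3), $u$ has order $(0,3s)$. It suffices to show that order $(i,j+2)$ implies order $(i+1,j)$.

In $T^*q$, the coefficient of $Xq$ is $\Gamma_0^3\Theta p_0/(n_0z)$, which is regular and bounded below. The first equation of (3.2) thus expresses $Xq$ as a regular function of $(u,\dot v)$ vanishing at zero. So $q$ has order $(i+1,j+1)$.

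Integrating (1.3c) shows that both $(1+y)^3-1$ and $\mu$ have the form
$$I_1\big(F(r,q)+r^2G(r,u)\big),$$
with $F$ and $G$ regular and vanishing at $u=0$. Each average $r^{-d-1}\int_0^r\tau^df(\tau)\,d\tau$ preserves orders. Near the center, this follows by rescaling the integration variable. Away from the center, it follows by differentiation. Moreover,
$$XI_1(r^2f)=z\Big(f-3r^{-5}\int_0^r\tau^4f(\tau)\,d\tau\Big).$$
Hence $y$ and $\mu$ have order $(i+1,j+1)$, and $v=e^h(1+y)^2\dot y$ has order $(i+1,j)$.

Finally, (1.3c) expresses $R'-1$ as a regular function of $u$ vanishing at zero. ∎

**Lemma A.3 (Uniqueness).** *Let $u_1,u_2$ solve (3.3) on a compact time interval with the same initial data. If $u_i$ and $\dot u_i$ are bounded and $|u_1|\le\delta_0/2$, then $u_1=u_2$.*

*Proof.* As long as $|u_2|\le\delta_0$, the equation shows that both solutions belong to the domain of $J$. By (4.3), their difference $d$ satisfies $A(u_1)\dot d=Jd+e$ with $\|e\|\lesssim\|d\|$. Therefore
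$$\frac{d}{dt}\langle A(u_1)d,d\rangle\lesssim\|d\|^2,$$
and Gronwall's inequality gives $d=0$. Since $\dot u_2$ is bounded, a continuity argument extends this to the whole interval. ∎

## Appendix B. Auxiliary results

**Lemma B.1 (Hardy's inequality in time).** *Let $g$ take values in a Hilbert space, with $\|g\|_*<\infty$, and let $G(t)=\int_{-\infty}^tg$. Then*
$$\beta^2\|G\|_*^2+\beta\|G(0)\|^2\le\|g\|_*^2.$$

*Proof.* For compactly supported $g$, integration by parts gives
$$\|g-\beta G\|_*^2=\|g\|_*^2-\beta\|G(0)\|^2-\beta^2\|G\|_*^2.$$
The general case follows by density. ∎

**Lemma B.2 (Moser inequalities).** *For $j\ge1$ and $b,b'\ge0$, functions on $(-\infty,0]$ satisfy*
$$\sup_te^{-bt}|g|\lesssim|g|_{1,b},\qquad |g|_{j,b}\le|g|_{j,b+b'},$$
$$|fg|_{j,b+b'}\lesssim|f|_{1,b}|g|_{j,b'}+|f|_{j,b}|g|_{1,b'},$$
$$|[\partial_t^j,f]\dot g|_{0,b+b'}\lesssim|f|_{2,b}|g|_{j,b'}+|f|_{j,b}|g|_{2,b'}.$$
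*If $F$ is smooth near zero, $F(0)=0$, and $|g|_{1,b}$ is small, then $|F(g)|_{j,b}\lesssim|g|_{j,b}$. If also $DF(0)=0$, then $|F(g)|_{j,2b}\lesssim|g|_{1,b}|g|_{j,b}$.*

*Proof.* The norm $|g|_{j,b}$ is equivalent to the $H^j$ norm of $e^{-bt}g$. The first four statements follow from the embedding $H^1\subset L^\infty$ and the usual product and commutator inequalities [T, Ch. 13, §3].

For compositions, write $F(g)=g\cdot G(g)$. Apply the unweighted composition inequality to $G(g)-G(0)$, and then use the product inequality. If $DF(0)=0$, then $G(0)=0$, and the weighted composition bound just proved applies to $G(g)$. ∎
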